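\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Definition}{Definition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}

\begin{document}

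\title[A decomposition theorem over quantum tori]{A decomposition theorem for modules\\ over quantum tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $q$-difference analogue of Kashiwara's semisimplicity conjecture, in any number of variables and for every $q$ which is not a root of unity. Proper restrictions and direct images of a simple holonomic module over a quantum torus are semisimple. Without properness, restriction to a hypersurface $u=c$, with $u$ a primitive monomial, has an explicit filtration with semisimple layers. No regularity is assumed. The result applies to hopfish tensor products, to the composition of bimodules, and to the specialization of difference Galois groups.
\end{abstract}

\maketitle

\section{Introduction}

Two observations lead to the problem solved here.

\begin{enumerate}
\item The algebraic irrational rotation algebra $\cA_1$ has invertible generators with $yx=qxy$. The hopfish tensor product of two modules, introduced by Blohmann, Tang, and Weinstein \cite{btw}, is the cokernel of $x\otimes x^{-1}-1$ on $M\otimes M'$. Over the quantum tori $\cA_n=\cA_1^{\otimes n}$, restriction to a subtorus, summation over a variable, and composition of bimodules are all built from the same operation $M\mapsto M/(u-c)M$, where $u$ is a monomial.

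\item For differential equations, the corresponding operations preserve semisimplicity once singularities are properly accounted for. For equations of geometric origin this is the decomposition theorem \cite{bbd}. For all holonomic $\mathcal D$-modules it was conjectured by Kashiwara \cite{ka} and proved by Mochizuki \cite{mo:wild}, after work of Drinfeld \cite{dr} and Sabbah \cite{sa:twistor}.
\end{enumerate}
It was found in \cite{btw}, by direct calculation, that the product of two simple modules defined by monomials is a direct sum of simple modules. The observations above suggest that this is an instance of a law valid for all holonomic modules over all quantum tori. We prove that it is.

A holonomic module $M$ has two natural lattices at $u=c$, obtained by transport from the two ends of the orbit $cq^{\bbZ}$. Their relative position defines $\cA_{n-1}$-modules $\psi^kM$, which play the part of the graded pieces of nearby cycles. Theorem~\ref{th:main} says that \emph{if $M$ is semisimple, so is every $\psi^kM$}. In the proper case the lattices coincide, and $M/(u-c)M$ itself is semisimple. The assertion is for every $c$, including the special values at which a simple module becomes reducible.

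The basic theory of holonomic $\cA_n$-modules is due to Sabbah \cite{sa:q}. For $n=1$ and $|q|\neq1$, they are described by sheaves on the elliptic curve $E=\bbC^*/q^{\bbZ}$ with two filtrations. This description is due to Kontsevich and Soibelman and rests on \cite{sau,vr}; see \cite{rh} for a proof in the case of bundles. Mochizuki \cite{mo:mono} related such modules, again for $n=1$, to monopoles on $\bbR\times E$. A Riemann--Hilbert correspondence for larger $n$ is part of the program announced in \cite{ks}, and monopoles in several variables appear in connection with difference modules in \cite{fz}. Specialization of difference Galois groups at sufficiently general parameters is studied in \cite{fe}. We know of no earlier analogue of the decomposition theorem for quantum tori.

In Section 2 we state the theorem and reduce it to two variables. In Section 3 we attach to a module two bundles on $E^2$, with a flag for each sector of a fan. When $|q|=1$, as for a rotation algebra, we first pass to another absolute value, possibly a $p$-adic one. Each point $b\in\bbR\times E$ then defines a variational problem, that of a monopole on one fibre, which we study in Section 4. The main step, in Section 5, is to show that the least energy is a harmonic function of $b$, up to an explicit correction. In Section 6 the maximum principle keeps approximate minimizers bounded as $b$ approaches the special fibre, and this forces that fibre to split.

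We never need an actual minimizer, and so we need no asymptotic theory of monopoles. The energy is a form of Donaldson's functional \cite{do:det}. Its subharmonicity is a minimum principle in the spirit of Kiselman \cite{ki}, proved by interpolating metrics as in \cite{cs,do:bvp}. The sum of squares behind it is modelled on Verbitsky's argument for hyperholomorphic bundles \cite{ve}.

We do not treat nearby cycles at $u=0,\infty$, or a hard Lefschetz theorem. We also remain in the algebraic setting of \cite{btw}, without $C^*$-completions.

\section{Specialization of holonomic modules}

\subsection{The two lattices}

Let $q\in\bbC^*$ not be a root of unity. The algebra $\cA_n$ has invertible generators $x_i,y_i$ with $y_ix_i=qx_iy_i$, all other pairs commuting. Elements of $Sp(2n,\bbZ)$ lift to monomial changes of generators. A left module is \textbf{holonomic} if it is finitely generated and has Gelfand--Kirillov dimension at most $n$. By a dimension count, each of its elements is killed by a nonzero Laurent polynomial in any $n+1$ of the generators.

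We shall often use the fact that a module which is finitely generated over the Laurent polynomials in the $x_i$ has no torsion over them. Indeed, the annihilator of the torsion is a nonzero ideal stable under each $x_i\mapsto qx_i$, so it contains a monomial.

Any primitive monomial can be made the generator $u=x_n$. Put $M(u)=\bbC(u)\otimes_{\bbC[u]}M$. The next argument goes back to Bieri and Strebel \cite{bs}, and for quantum tori to Brookes and Groves \cite{bg}.

\begin{Lemma}\label{le:noether}
If $M$ is holonomic, then after a monomial change of the generators of $\cA_{n-1}$, the module $M(u)$ is finitely generated over $\cR=\bbC(u)[x_1^{\pm1},\dots,x_{n-1}^{\pm1}]$.
\end{Lemma}

\begin{proof}
Let $m$ run over a finite set of nonzero generators of $M$. For each set $J$ of $n$ generators of $\cA_{n-1}$, choose a nonzero Laurent polynomial $f_J$ in them, over $\bbC(u)$, which kills $m$. Call a weight in $\bbR^{2n-2}$ bad for $m$ if no $f_J$ has a unique monomial of greatest weight. The bad weights lie in finitely many subspaces on which any $n$ coordinates are dependent, and these have dimension at most $n-1$. Rational Lagrangian subspaces are dense, so we may assume that no nonzero weight vanishing on the $x_i$ is bad.

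For $p\in\bbZ^{n-1}$, give $x^ay^b$ the weight $p\cdot b$. By compactness, some $f_J$ has a monomial whose weight exceeds all the others by $\epsilon|p|$, with $\epsilon>0$ independent of $p$. Hence $y^pm$ is an $\cR$-combination of elements $y^{p+p'}m$ with $p'$ bounded and $p\cdot p'\le-\epsilon|p|$. For large $p$ we have $|p+p'|<|p|$. So the $\bbC(u)\otimes\cA_{n-1}$-module $M'$ generated by the $m$'s is finitely generated over $\cR$.

The relations in $x_1,\dots,x_n,y_i$ show that $M(u)$ has finite rank over $\cR$. The successive quotients of the chain $\sum_{|j|\le N}y_n^jM'$ have no torsion, so the chain stabilizes.
\end{proof}

Fix $c\in\bbC^*$. Let $\pi=u-c$, and let $\cO\subset\bbC(u)$ be the local ring at $c$. Choose a finitely generated $\cA_{n-1}[u^{\pm1}]$-submodule $M_0$ spanning $M(u)$. Two such choices, for instance $M_0$ and $y_nM_0$, have the same localization at all but finitely many points. Therefore
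\[
\Lambda_\pm=\cO\,y_n^{\pm N}M_0\qquad(N\gg0)
\]
depends neither on $N$ nor on $M_0$.

\begin{Definition}
Let $G^k$ be the image of $\Lambda_+\cap\pi^k\Lambda_-$ in $\Lambda_+/\pi\Lambda_+$. We put $\psi^kM=G^k/G^{k+1}$.
\end{Definition}

Only finitely many $\psi^kM$ are nonzero. They are holonomic, since in the coordinates of Lemma~\ref{le:noether} they are finitely generated over the Laurent polynomials in $x_1,\dots,x_{n-1}$.

\begin{Theorem}\label{th:main}
Let $q$ not be a root of unity, and let $M$ be a semisimple holonomic $\cA_n$-module. For all $c\in\bbC^*$ and $k\in\bbZ$, the $\cA_{n-1}$-module $\psi^kM$ is semisimple.
\end{Theorem}

The relation with restriction is as follows.

\begin{Proposition}\label{pr:restrict}
Let $M$ be simple and holonomic. If $M(u)=0$, then $M/\pi M$ is simple or zero. Otherwise $\cO M=\Lambda_++\Lambda_-$, and the images of $\cO M\cap\pi^{-k}(\Lambda_+\cap\Lambda_-)$, $k\ge0$, filter $M/\pi M$ with layers
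\[
\psi^0M,\quad\psi^1M\oplus\psi^{-1}M,\quad\psi^2M\oplus\psi^{-2}M,\quad\dots
\]
\end{Proposition}

\begin{proof}
If $M(u)=0$, then $M=\bigoplus_jy_n^jM'$ for an eigenspace $M'$ of $u$, which must be simple. Otherwise $M\subset M(u)$, and we take $M_0\subset M$. The elements $m\in M$ with $y_n^jm\in\Lambda_++\Lambda_-$ for all $j$ form a submodule. It contains $f(u)M_0$ for some polynomial $f\ne0$, so it is $M$. Finally, the bigraded piece of index $(a,b)$ for the filtrations $\pi^a\Lambda_+$ and $\pi^b\Lambda_-$ is $\psi^{b-a}M$. The $k$-th layer consists of the pieces with $\max(a,b)=0$ and $\min(a,b)=-k$.
\end{proof}

\subsection{Systems and their slopes}\label{ss:slopes}

Let $\bbK$ be an algebraically closed field of characteristic zero containing $q$. A \textbf{system} is a free $\bbK(x_2)[x_1^{\pm1}]$-module $\bV$ of finite rank $r$ with a compatible action of $\cA_2$. The modules $\psi^k\bV$ are defined as above, with $u=x_2$.

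Complete a primitive vector $\tau\in\bbZ^2$ to a basis $\tau,\tau'$, and let $\xi,\eta$ be the dual monomials in $x_1,x_2$. Thus $y^\tau$ multiplies $\xi$ by $q$ and fixes $\eta$. We use the slope decomposition \cite[\S14.4]{ke}: a difference module over a complete discretely valued field with an isometric automorphism is uniquely a direct sum of pure modules of distinct slopes, and the slopes of a cyclic module are given by its Newton polygon. Our field is $\bbK(\eta)((\xi))$, and an operator $y$ is pure of integer slope $d$ if $\xi^{-d}y$ maps some lattice onto itself.

Filter $\bV$ over $\bbK(x_1,x_2)$ with quotients which are cyclic for $y_j$. Their Newton polygons show that the slopes of $y_j$ are values at $\tau$ of finitely many rational linear forms, independent of $\tau$. We call $\bV$ \textbf{unramified} if these forms can be chosen with even integer coefficients. Every system becomes unramified when $x_1,x_2,q$ are replaced by suitable $m$-th roots.

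For an unramified system, the decompositions for $y_1$ and $y_2$ have a common refinement, by uniqueness. On each summand the two normalized operators have bounded powers and commute up to a constant, so they preserve a common lattice. The slope of $y^\gamma$ on that summand is therefore linear in $\gamma$. We conclude that there is a finite set of integer symmetric forms $\lambda$ such that, for every primitive $\tau$, each slope of $y^\tau$ is one of the numbers $\lambda(\tau,\tau)$.

\subsection{Reduction to two variables}

Sections 3 to 6 are devoted to the following case.

\begin{Theorem}\label{th:core}
Let $\bbK$ be $\bbC$ or $\bbC_p$, and let $0<|q|<1$. Let $\bV$ be an unramified system which is absolutely simple as a module for $x_1,y_1$ over the field $\bbK(x_2)$. Then every $\psi^k\bV$ is semisimple.
\end{Theorem}

\begin{Proposition}
Theorem~\ref{th:core} implies Theorem~\ref{th:main}.
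\end{Proposition}

\begin{proof}
We first treat semisimple systems over any algebraically closed field of characteristic zero and of the cardinality of $\bbC$. Such a field is isomorphic to $\bbC$ or to some $\bbC_p$ in such a way that $|q|<1$. This is clear for transcendental $q$, and otherwise follows from Kronecker's theorem and the product formula.

We may extract $m$-th roots of $x_1,x_2,q$, or replace $(x_2,y_2)$ by $(x_2^{1/m},y_2^m)$. By Galois descent and Clifford's argument, these operations keep $\bV$ semisimple and do not affect the conclusion. We use induction on the rank, and assume $\bV$ simple and unramified. Its socle for $x_1,y_1$ is stable under $y_2$, hence is $\bV$. So the commutant $H$ of $x_1,y_1$ is a semisimple $\bbK(x_2)$-algebra. If $H=\bbK(x_2)$, Theorem~\ref{th:core} applies.

Otherwise consider the centre of $H$. Its branch locus is stable under $x_2\mapsto qx_2$, so it lies in $\{0,\infty\}$. After the second operation, the centre is split and $y_2$ fixes its idempotents. Then either $\bV$ decomposes and induction applies, or $H=\End W$ by Tsen's theorem, with $\dim W>1$. In the latter case the Skolem--Noether theorem gives an action of $y_2$ on $W$, and $\bV=\bV'\otimes W$ with $\bV'=\Hom_H(W,\bV)$ simple of smaller rank. A basis of $W$ adapted to its two lattices shows that $\psi^k\bV$ is a direct sum of modules $\psi^j\bV'$.

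Now let $M$ be simple, with $n\ge2$ and coordinates as in Lemma~\ref{le:noether}. For $i<n$, let $F$ be the field generated by the $x_j$ with $j\ne i,n$. The localization of $M(u)$ is a system in $x_i,u$ over $F$. It is semisimple, because its socle is stable under the other $y_j$, and it stays so over $\overline F$. Since $\psi^k$ commutes with this base change, $W=K\otimes\psi^kM$ is semisimple for each $y_i$ separately, where $K=\bbC(x_1,\dots,x_{n-1})$. The same holds for $\End_KW$, since a faithful semisimple representation makes the difference Galois group \cite{vs} reductive.

Let $W'\subset W$ be stable under all the $y_i$, and suppose that some projection onto $W'$ commutes with $y_1,\dots,y_{j-1}$. The maps $W\to W'$ which commute with these operators and are scalar on $W'$ form a vector space $P$ over $K'=\bbC(x_j,\dots,x_{n-1})$. The module $K\otimes_{K'}P$ embeds in $\End_KW$ and maps onto $K$. So it has a $y_j$-invariant element mapping to $1$. Giving $x_1,\dots,x_{j-1}$ general values in the factor $K$, we obtain a projection which also commutes with $y_j$. By induction, $W$ is semisimple. No subquotient of $\psi^kM$ has torsion, so $\psi^kM$ and $W$ have the same lattice of submodules.
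\end{proof}

\section{Construction of the flags}

From now on $\bV$ is as in Theorem~\ref{th:core}, and $E=\bbK^*/q^{\bbZ}$. Over $\bbC_p$, ``analytic'' means rigid analytic. In both cases, analytic bundles on $E^2$ and meromorphic maps between them are algebraic.

\subsection{The two bundles}

In a basis, $y^\gamma Y=A_\gamma^{-1}Y(q^\gamma x)$ for $\gamma\in\bbZ^2$. The maps $(x,v)\mapsto(q^\gamma x,A_\gamma(x)v)$ have no singularities where $|x_2|$ is small, and there they define a bundle $V_+$ on $E^2$. The region where $|x_2|$ is large defines a bundle $V_-$. The matrices $A_{(0,N)}$ identify the two meromorphically, and isomorphically outside $E\times S$ for a finite set $S$. Along $x_2=c$, the bundles $V_\pm$ correspond to the lattices $\Lambda_\pm$. We state results for $V_+$; those for $V_-$ follow by inverting $x_2$ and $y_2$.

A \textbf{$\tau$-curve} in $E^2$ is a curve on which $\eta$ is constant. A line bundle has \textbf{type} $\lambda$, an integer symmetric matrix, if it is algebraically equivalent to the one given by $A_{e_j}=x^{-\lambda e_j}$. Its degree on $\tau$-curves is $\lambda(\tau,\tau)$.

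Represent a nonzero vector of $V_+$ by $(x,v)$ with $|x_2|$ small, put $v_\gamma=A_\gamma(x)v$, and define
\[
\omega_v(t)=\limsup_{N\to\infty}\frac{\log\|v_{[Nt]}\|}{N^2\log|q|^{-1}},\qquad t\in\bbR^2,\ t_2\ge0 .
\]
Since $\log\|A_{e_j}(q^\gamma x)^{\pm1}\|\le C(1+|\gamma|)$, this function is continuous, homogeneous of degree two, and independent of the representative. Outside $E\times S$ it is defined and continuous on the whole plane.

The next lemma is the slope filtration of \cite{sau}, with a parameter.

\begin{Lemma}\label{le:ray}
Let $\tau$ be primitive, with $\tau_2\ge0$. The conditions $\omega_v(\tau)\le d/2$ define a filtration of $V_+$ by subbundles, which jumps at the slopes $d$ of $y^\tau$. On every $\tau$-curve, the graded piece of index $d$ is an iterated extension of line bundles with multipliers $c_j\eta^{-a_j}\xi^{-d}$, for fixed $c_j\in\bbK^*$ and $a_j\in\bbZ$. If $w$ is the Pl\"ucker vector of a subspace whose induced filtration has jumps $d_1,\dots,d_k$, then
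\begin{equation}\label{eq:growth}
\log\|w_{N\tau}\|=\tfrac12(d_1+\dots+d_k)N^2\log|q|^{-1}+O(N).
\end{equation}
The upper bound is uniform for $\|w\|\le1$ and $x$ in a closed polyannulus.
\end{Lemma}

\begin{proof}
By Section~\ref{ss:slopes}, in some formal basis $A_\tau$ and $A_{\tau'}$ are block diagonal, with blocks $\xi^{-d}B$ and $\xi^{-a}B'$, where $B$ and $B'$ are invertible at $\xi=0$. The commutation relation shows that $B(0,q\eta)$ is conjugate to $q^{-a}B(0,\eta)$. So $\eta^aB(0,\eta)$ has constant eigenvalues.

Approximate this basis to high order by a rational one. Work on the product of a small disc in $\xi$ with an annulus in $\eta$ which covers $E$ and avoids the finitely many exceptional values of $\eta$. We can arrange that $|x_2|$ is small there. Write $A_\tau$ in $2\times2$ block form, with first block corresponding to the least $d$. The graph of a matrix $Y$ is invariant when
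\[
Y=A_{22}^{-1}\bigl(Y(q\xi,\eta)(A_{11}+A_{12}Y)-A_{21}\bigr).
\]
Here $\|A_{22}^{-1}\|\,\|A_{11}\|=O(\xi)$, and $A_{12},A_{21}$ vanish to high order. So the right side is a contraction of the unit ball of analytic matrices. Repeating this on the quotient, we make $A_\tau$ block upper triangular, with increasing $d$ and unchanged leading terms. This gives \eqref{eq:growth}. It also identifies the filtration with the one by growth, which is invariant under $\bbZ^2$ and so descends to $E^2$.

Finally fix $\eta$, and choose an eigenvalue $\nu$ of $B(0)$ such that no $\nu q^j$ with $j>0$ is an eigenvalue. The equation $\nu Y(q\xi)=B(\xi)Y(\xi)$ has a convergent solution with $Y(0)\ne0$. This gives a line subbundle with multiplier $\nu\xi^{-d}$, and we continue with the quotient.
\end{proof}

\subsection{Sectors and walls}

Consider the finitely many forms $Q(t)=\frac12\lambda(t,t)$ of Section~\ref{ss:slopes}. The \textbf{walls} are the four coordinate rays and the rays on which two different forms agree. They cut the plane into \textbf{sectors}.

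\begin{Proposition}\label{pr:flags}
For each sector in the upper half-plane, $V_+$ has a complete flag of subbundles $F_i$ such that $L_i=F_i/F_{i-1}$ has a type $\lambda^i$. The forms $Q_i(t)=\frac12\lambda^i(t,t)$ satisfy $Q_1\le\dots\le Q_r$ on the closed sector, and there $\omega_v=Q_i$ for $v\in F_i\setminus F_{i-1}$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{le:ray} and continuity, each $\omega_v$ equals a single form $Q$ on the sector. So the filtration of Lemma~\ref{le:ray} is the same for all rational directions inside it. Twist the graded piece belonging to $\lambda$ by a line bundle of type $-\lambda$. The result $U$ is semistable of degree zero on all $\tau$-curves, for all these directions. It suffices to show that $U$ is an iterated extension of line bundles of type $0$.

Fix $\tau$, and let $c_j\eta^{-a_j}$ be the multipliers of $U$. The line bundle with $A_\tau=c_j\eta^{-a_j}$ and $A_{\tau'}=\xi^{-a_j}$ maps nontrivially to $U$ on every $\tau$-curve \cite{at}. It does so globally after a twist from the base of this family of curves. The type $\mu$ of the twisted bundle has $\mu(\tau,\tau)=0$, and $\mu(t,t)\le0$ for $t$ near $\tau$ by semistability. Hence $a_j=\mu(\tau,\tau')=0$. A general twist of $U$ of type $0$ now has no cohomology on any $\tau$-curve, so $\chi(U)=0$.

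The Fourier--Mukai transform of $U$ is nonzero \cite{mu}. So some twist of type $0$ has cohomology, and then it has nonzero $H^0$ or $H^2$. Thus there is a nonzero map $P\to U$ or $U\to P$, with $P$ of type $0$. By semistability its zero set is a union of $\tau$-curves for two different $\tau$, hence is empty. We conclude by induction, applied to the cokernel or the kernel.
\end{proof}

A \textbf{splitting} for a flag is an identification of the bundle with $\bigoplus L_i$ which induces the flag and the identity on its quotients.

\begin{Lemma}\label{le:wall}
Let $F,F'$ be the flags on the two sides of a wall with direction $\tau$. Outside a finite union $Z$ of $\tau$-curves, all $F_i\cap F_j'$ have constant rank. For irrational $\tau$ we may take $Z$ empty.
\end{Lemma}

\begin{proof}
Both flags refine the filtration by $\omega_v(\tau)$, so we consider one of its graded pieces. For rational $\tau$, the flags restrict on each $\tau$-curve to composition series in the abelian category of semistable bundles of a given slope. So the ranks are constant along the curve. For horizontal walls we first discard $E\times S$.

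For irrational $\tau$, suppose that there is a nonzero map between two of the line bundles in question. The difference of their types is semidefinite and has an irrational null vector, so it is zero and the map is an isomorphism. Their iterated extensions therefore form an abelian category of bundles on $E^2$.
\end{proof}

Outside $Z$, the Zassenhaus lemma matches each $L_i$ with a quotient of $F'$, which we denote by $L_i'$. The divisor of this isomorphism lies in $Z$, so
\begin{equation}\label{eq:match}
\lambda'^{\,i}(\tau,\cdot)=\lambda^i(\tau,\cdot).
\end{equation}
We write $F^>_\pm$ and $F^<_\pm$ for the flags of $V_\pm$ in the sectors adjacent to $e_1$ and $-e_1$. We enlarge $S$ so that it contains the class $z_0$ of $c$ and accounts for the sets $Z$ of both horizontal walls.

\subsection{Submodules and stability}

Let $W$ be a subbundle of $V_+$ on a curve $E\times\{z_2\}$. Put $d_i=\lambda^i_{11}$, and let $I^>(W)$ be the set of $i$ for which $W\cap F_i^>\ne W\cap F_{i-1}^>$ generically. Define $I^<(W)$ likewise. The degree of $W$ is at most the sum of the $d_i$ over either set. We call $W$ a \textbf{subobject} if equality holds for both. In that case the flags induce flags of $W$ and of $V_+/W$, whose quotients are the corresponding $L_i$.

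\begin{Lemma}\label{le:alg}
Subobjects correspond bijectively to submodules of the specialization of $\bV$ at a small lift $x_2$ of $z_2$.
\end{Lemma}

\begin{proof}
Let $W$ have rank $k$ and degree $d$. Its determinant has a multiplier $\nu x_1^{-d}$. So $W$ has a nowhere vanishing analytic Pl\"ucker vector $w$ on $\bbK^*$, with
\begin{equation}\label{eq:plucker}
\textstyle(\bigwedge^kA_{e_1})\,w(x_1)=\nu x_1^{-d}\,w(qx_1).
\end{equation}
By \eqref{eq:growth} for $\tau=\pm e_1$, the vector $w$ has polynomial growth at $0$ and $\infty$ exactly when $W$ is a subobject. This is the condition that $w$ be a Laurent polynomial.
\end{proof}

\begin{Lemma}\label{le:stable}
Nonzero proper subobjects $W$ exist for only countably many $z_2$, and each of them satisfies
\[
\sum_{i\in I^>(W)}\lambda^i_{12}>\sum_{i\in I^<(W)}\lambda^i_{12},
\]
where each sum refers to the types of the corresponding flag.
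\end{Lemma}

\begin{proof}
The \emph{breadth} of $w$ is the difference between its highest and lowest exponents. The existence of a nonzero proper submodule with breadth at most a given number is a Zariski closed condition on $x_2$. By absolute simplicity it holds for finitely many $x_2$. This proves the first claim. It also shows that the breadth of
\[
\textstyle w^N(x_1)=(\bigwedge^kA_{(0,N)})(x_1,x_2)\,w(x_1),
\]
which is the Pl\"ucker vector at $q^Nx_2$, tends to infinity.

Choose a rational basis in which $\bigwedge^kA_{e_2}$ equals $\bigoplus_ax_1^{-a}B_a$ to high order in $x_1$, with $B_a$ invertible at $x_1=0$. Let $a(N)$ be the largest $a$ for which the component of $w^N$ in block $a$ has the least order at $x_1=0$. For large $N$, the next step lowers the order of this component by $a(N)$ and multiplies its leading coefficient by $B_{a(N)}(0,q^Nx_2)$. No component with smaller $a$ then has least order. So $a(N)$ is eventually nondecreasing, hence equal to a constant $\alpha$. The inverses of the multiplying matrices have norm at most $e^{CN}$. Returning to the original basis, we find that $w^N$ has order $-\alpha N+O(1)$, and that it has a coefficient of norm at least $e^{-CN^2}$ whose exponent is $-\alpha N+O(1)$.

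Apply \eqref{eq:growth} with $\tau=(l,1)$, for a large integer $l$. With \eqref{eq:plucker} it gives, uniformly for $|x_1|=1$,
\[
\log\|w^N(q^{lN}x_1)\|\le N^2\log|q|^{-1}\sum_{I^>}\bigl(l\lambda^i_{12}+\tfrac12\lambda^i_{22}\bigr)+O(N).
\]
Cauchy's inequality yields $l\alpha\le l\sum_{I^>}\lambda^i_{12}+C$, with $C$ independent of $l$. So $\alpha\le\sum_{I^>}\lambda^i_{12}$. In the same way, the highest exponent of $w^N$ is $-\alpha'N+O(1)$ with $\alpha'\ge\sum_{I^<}\lambda^i_{12}$. Since the breadth tends to infinity, $\alpha>\alpha'$.
\end{proof}

By Lemma~\ref{le:alg}, Theorem~\ref{th:core} now says that every subobject of $G^k/G^{k+1}$, on the curve $E\times\{z_0\}$, has a complementary subobject. This is an algebraic statement about bundles on $E^2$, as are the properties of the flags which we shall use. Choosing a field isomorphism $\bbK\cong\bbC$, we may therefore assume that $E$ is a complex elliptic curve.

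Splittings will be smooth. By Lemma~\ref{le:wall}, adjacent flags have a common splitting outside $Z$, in which they order the same summands in two ways.

\section{The energy of a path of metrics}

\subsection{Metrics and flags}

Integrals and $L^2$ norms on elliptic curves and on $E^2$ refer to invariant measures of mass one. We scale the flat coordinate on $E$ so that each $L_i$ has a metric $k_i$ with $\partial_a\db_b\log k_i=-\lambda^i_{ab}$, where $\partial_a=\partial/\partial z_a$. We fix these metrics. The curvature of a metric $g$ is written $K_{a\bar b}=\db_b(g^{-1}\partial_ag)$ in a holomorphic frame, and $\nabla_a$ is the $(1,0)$ part of its connection.

Given a flag $F$, a metric $g$ amounts to a splitting, the orthogonal one, together with metrics $e^{f_i}k_i$ on the $L_i$. In this splitting, $\db_b$ differs from the diagonal operator by a strictly upper triangular matrix $\beta_b$, and
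\begin{equation}\label{eq:curv}
K_{a\bar b}=\diag(\partial_a\db_bf_i-\lambda^i_{ab})-\db_b\beta_a^*-\nabla_a\beta_b+[\beta_b,\beta_a^*].
\end{equation}
The squared norm of the $(i,j)$ entry of an endomorphism carries the factor $e^{f_i-f_j}$. Put
\[
\sn_{a\bar b}=\tfrac12\sum_i\partial_af_i\,\db_bf_i+\tr(\beta_b\beta_a^*),\qquad
\sm_{a\bar b}=\sn_{a\bar b}+\sum_i\lambda^i_{ab}f_i .
\]
We regard their real parts as symmetric forms $\sn_F,\sm_F$ on $\bbR^2$.

Vary $g$, and write $s=g^{-1}\dot g=\diag(\dot f_i)+\nu+\nu^*$, with $\nu$ strictly upper triangular. Then $\dot\beta_b=-\db_b\nu$. Pairing \eqref{eq:curv} with $s$, we obtain
\begin{equation}\label{eq:var}
\dot\sm_{a\bar b}=-\tr(sK_{a\bar b})+\db_b\tr(s\alpha_a^*)+\partial_a\tr(s\alpha_b),\qquad
\alpha_b=\tfrac12\diag(\db_bf_i)-\beta_b .
\end{equation}

On a single elliptic curve, with $d_i=\deg L_i$, put
\[
\ell_i=\int f_i,\qquad\sN_F=\int\sn\ge0,\qquad\sM_F=\sN_F+\sum d_i\ell_i .
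\]
By \eqref{eq:var}, $\sM_F$ is Donaldson's functional, and it depends on $F$ only through an additive constant. We recall from \cite{do:det,si} that
\begin{equation}\label{eq:don}
\sM_F(ge^s)=\sM_F(g)-\int\tr(sK)+\int\sum_{a,b}\Psi(\mu_a-\mu_b)\,|(\db s)_{ab}|^2,
\end{equation}
where $\mu_a$ are the eigenvalues of $s$ and $\Psi(x)=(e^x-x-1)/x^2$.

We use the $L^2$ distance between metrics, whose geodesics are the curves $ge^{\rho s}$. The $\ell_i$ are Lipschitz for it. Along geodesics $\sM_F$ is convex. So is $\ell_1+\dots+\ell_i$, which is the integral of the logarithm of the determinant on $F_i$, and it is affine for $i=r$. Consequently
\begin{equation}\label{eq:convex}
\sM_F-\sum a_i\ell_i\quad\text{is convex whenever }a_1\le\dots\le a_r .
\end{equation}

\subsection{Definition of the energy}

A \textbf{weighted bundle} is a bundle $V$ on $E$ with two flags $F^>,F^<$ and, for each flag, polynomials $p_i(t)=\frac12d_it^2+w_it+\mathrm{const}$. We require that $\dot p_i^>(R)$ and $-\dot p_i^<(-R)$ be nondecreasing in $i$ for all $R\ge R_0$. Subobjects are defined as before. They and their quotients are weighted bundles, and we put
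\[
\delta(W)=\sum_{I^>(W)}w_i^>-\sum_{I^<(W)}w_i^< .
\]

For a smooth path of metrics $h(t)$, $t\in\bbR$, put $\phi=h^{-1}\dot h$ and
\[
e_F=\tfrac12\|\phi-\diag(\dot p_i)\|^2+\sN_F,\qquad B_F=\sum\dot p_i\,(\ell_i-\tfrac13p_i).
\]

\begin{Definition}
The \textbf{energy} of the path is
\[
\cE(h)=\int_0^\infty e_{F^>}\,dt+\int_{-\infty}^0e_{F^<}\,dt-B_{F^>}(0)+B_{F^<}(0).
\]
A path is \textbf{admissible} if its energy is finite and if, near each end, its splitting for the corresponding flag is constant and the $f_i$ depend only on $t$.
\end{Definition}

Put $T_F=\frac12\|\phi\|^2+\sM_F$ and $D_F=\frac16\sum(2p_i\ddot p_i-\dot p_i^2)$. Expanding the square gives $e_F=T_F-D_F-\dot B_F$. Hence
\begin{equation}\label{eq:half}
\int_0^Re_F\,dt-B_F(0)=\int_0^R(T_F-D_F)\,dt-B_F(R),
\end{equation}
and similarly on the negative half-line.

\begin{Lemma}\label{le:tail}
An admissible path can be changed, arbitrarily far out and with arbitrarily small increase in energy, so that it ends like any other given admissible path.
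\end{Lemma}

\begin{proof}
We treat $t\to+\infty$. Finite energy implies that $u_i=f_i-p_i$ is $o(\sqrt t)$. The choice $u_i=2i\log t$ has finite energy for every splitting, since then $e^{f_i-f_j}=O(t^{-2})$ for $i<j$. Interpolate linearly to this choice over $[R,2R]$. Then change the splitting in unit time, and interpolate to the desired $u_i$ over $[3R,4R]$. Since $\|\beta\|^2$ is convex in the $u_i$, the cost tends to zero as $R\to\infty$. Here and below, corners can be rounded off.
\end{proof}

Every chain of subobjects consists of sums of $L_i$'s in a suitable splitting. By the lemma, we may arrange that a path ends in such splittings. We then call it \textbf{adapted} to the chain.

\begin{Lemma}\label{le:add}
If $h$ is adapted to a subobject $W$, then
\[
\cE_V(h)=\cE_W(h)+\cE_{V/W}(h)+\Theta_W(h),
\]
where $\Theta_W$ is the squared $L^2$ norm, on $\bbR\times E$, of the blocks $W^\perp\to W$ of $\phi$ and of $\db$. Multiplying $h$ by $e^\rho$ on $W$, and keeping it on $W^\perp$, multiplies $\Theta_W$ by $e^\rho$ and adds $-\rho\,\delta(W)$ to $\cE_W$.
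\end{Lemma}

\begin{proof}
Reorder the summands of the final splitting to get a holomorphic flag $F'$ which runs through $W$ first. The functionals $\sM_F$ and $\sM_{F'}$ agree at a metric with this splitting, hence everywhere. For $F'$, the right side of \eqref{eq:half} visibly decomposes as stated. The last assertion follows from the definitions.
\end{proof}

\subsection{Degenerating sequences}

The following is a version of the compactness argument of Uhlenbeck--Yau \cite{uy} and Simpson \cite{si}. Convexity is used for a similar purpose in \cite{jms}.

\begin{Proposition}\label{pr:degen}
Consider a sequence of weighted bundles, with a common $R_0$, which converges smoothly on a fixed Hermitian bundle $(V,g_0)$ to a weighted bundle with $\delta(V)=0$. Let $h_j$ be admissible paths with $h_j(0)=g_0e^{s_j}$. Suppose that $m_j=\|s_j\|\to\infty$ and $\cE(h_j)\le o(m_j)$.

Then a subsequence of $s_j/m_j$ converges in $L^2$ to an endomorphism $s$ with constant eigenvalues. The sum $W_\mu$ of its eigenspaces with eigenvalue at most $\mu$ is a subobject of the limit, and $\int\delta(W_\mu)\,d\mu\le0$.
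\end{Proposition}

\begin{proof}
The integrals of $e_{F^>}$ and $e_{F^<}$ are $O(m_j)$. So for $|t|\le R_j=m_j^{1/4}$, the metric $h_j(t)$ is at distance $o(m_j)$ from $h_j(0)$. Let $g_0e^{m_j\sigma_j^>}$ be a value of $h_j$ on $[0,R_j]$ at which $\sN_{F^>}$ is least, and define $\sigma_j^<$ likewise. Since the space of metrics has nonpositive curvature, both $\sigma_j$ differ from $s_j/m_j$ by $o(1)$ in $L^2$.

For fixed $R\ge\max(R_0,1)$, the functionals
\[
\Phi^>=R\,\sN_{F^>}-\sum w_i^>\ell_i^>,\qquad\Phi^<=R\,\sN_{F^<}+\sum w_i^<\ell_i^<
\]
are convex by \eqref{eq:convex}. The sum of their values at the two chosen metrics is at most $\cE(h_j)+o(m_j)\le o(m_j)$. Hence, for each fixed $\rho\ge1$,
\begin{equation}\label{eq:ray}
\Phi^>(g_0e^{\rho\sigma_j^>})+\Phi^<(g_0e^{\rho\sigma_j^<})\le CR+o(1).
\end{equation}
In particular $\sM(g_0e^{\rho\sigma_j})\le C\rho$ for large $j$. Since $\Psi(x)$ is at least a constant times $(1+|x|)^{-1}$, Eq.~\eqref{eq:don} bounds $\int|\db\sigma_j|^2/(1+|\sigma_j|)$. By H\"older's inequality, $\sigma_j$ is bounded in $W^{1,4/3}$. So a subsequence converges to some $s$, weakly there and strongly in $L^2$.

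By lower semicontinuity, \eqref{eq:ray} holds for $s$ and all $\rho$. As $\rho\to\infty$, $\rho\Psi(\rho x)$ tends to $\infty$ for $x\ge0$ and to $1/|x|$ for $x<0$. Therefore $(\db s)_{ab}=0$ unless $\mu_a<\mu_b$. It follows that the eigenvalues are constant and that $s\in W^{1,2}$. The orthogonal projections $\Pi$ onto the $W_\mu$ lie in $W^{1,2}$ and satisfy $(1-\Pi)\db\Pi=0$. On a curve, such projections define holomorphic subbundles \cite{uy}.

Let $\mu_+$ be the greatest eigenvalue. Along $g_0e^{\rho s}$, the asymptotic slope of $\sM$ is $\mu_+\deg V-\int^{\mu_+}\deg W_\mu\,d\mu$. That of $\ell_i$ is $\mu_+$ minus the measure of the set of $\mu\le\mu_+$ with $i\in I(W_\mu)$. Dividing \eqref{eq:ray} by $\rho$, we get
\[
\int\Bigl[R\Bigl(\sum_{I^>(W_\mu)}d_i+\sum_{I^<(W_\mu)}d_i-2\deg W_\mu\Bigr)+\delta(W_\mu)\Bigr]d\mu\le0 .
\]
The coefficient of $R$ is nonnegative, and $R$ is arbitrarily large. So that coefficient vanishes, and both assertions follow.
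\end{proof}

\section{Verification of harmonicity}

Let $X=\bbR\times E$, with points $b=(t_2,z_2)$ and flat Laplacian $\Delta=\partial_{t_2}^2+\partial_2\db_2$. For $\pm t_2\ge0$, the restriction of $V_\pm$ to $E\times\{z_2\}$ is a weighted bundle, with flags $F_\pm^>,F_\pm^<$ and polynomials $p_i(t_1)=Q_i(t_1,t_2)$. The sums $\sum\lambda^i$ and $\chi=\sum\det\lambda^i$ express the Chern character of $V_\pm$, so they do not depend on the flag. Thus $\delta(V_\pm)=0$ and $D_F=\chi t_2^2/6$.

We denote the energy by $\cE_\pm(b,h)$, and its infimum over admissible paths by $\cI(b)$. We shall see that the two definitions agree at $t_2=0$ when $z_2\notin S$. There $\cI\ge0$, since $B_F(0)=0$. A path which ends in fixed splittings over $E^2$, with $f_i=Q_i+2i\log|t_1|$, shows that $\cI$ is bounded above for bounded $t_2$.

\subsection{Crossing a wall}

For adjacent flags write $k_i'=e^{\kappa_i}k_i$. By \eqref{eq:match}, $\kappa_i$ is constant on $\tau$-curves, and it has logarithmic singularities along $Z$. It is constant if the wall is irrational. For the horizontal walls we take $F=F_+$ and $F'=F_-$, and we put
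\[
\Gamma(z_2)=\sum_{F^<}\lambda^i_{12}\kappa_i-\sum_{F^>}\lambda^i_{12}\kappa_i .
\]
For two flags of the same bundle, Eq.~\eqref{eq:var} shows that the form $\bc_{F,F'}=\int_{E^2}(\sm_F-\sm_{F'})$ does not depend on the metric. Put $\bc_\pm=\bc_{F_\pm^>,F_\pm^<}(e_1,e_2)$.

\begin{Lemma}\label{le:cross}
At a wall which is not horizontal, $\bc_{F,F'}(\tau,\cdot)=\sum\lambda^i(\tau,\cdot)\int\kappa_i$. Moreover $\int\Gamma=\bc_--\bc_+$.
\end{Lemma}

\begin{proof}
Let $g^*$ be a metric outside $Z$ for which a common splitting is orthogonal and the $f_i$ are constant in the direction $\tau$. Then $f_i-f_i'=\kappa_i$, and pointwise
\begin{equation}\label{eq:split}
(\sm_F-\sm_{F'})(\tau,\cdot)=\sum\lambda^i(\tau,\cdot)\,\kappa_i .
\end{equation}
This settles irrational walls. For a rational wall, let $\sN_F$ be the integral of $\sn_F(\tau,\tau)$ over a $\tau$-curve outside $Z$. Both flags refine the filtration by degree on that curve, so $\sN_F-\sN_{F'}$ is independent of the metric. It vanishes at $g^*$, hence always.

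Let $\zeta$ be a local equation of $Z$ which is constant on $\tau$-curves. Call a metric outside $Z$ \emph{moderate} if it is comparable to a smooth metric up to powers of $|\zeta|$, and if $\sN_F$ is bounded. Smooth metrics are moderate; at a horizontal wall this holds for smooth metrics on either of $V_\pm$.

We can also choose $g^*$ moderate. Local meromorphic lifts of the $L_i$ to the intersections of the flags, glued by a partition of unity, give a common splitting with polynomial growth. Taking $f_i=-Ni\log|\zeta|$ near $Z$, with $N$ large, then makes $\beta$ bounded.

Join two moderate metrics by a geodesic. Along it $|s|=O(|\log|\zeta||)$, and $\sN_F$ stays bounded by \eqref{eq:convex}. Integrate the $(\tau,\cdot)$ component of \eqref{eq:var} over $|\zeta|>\epsilon$. The derivative along $\tau$ contributes nothing. The other divergence involves only $\alpha_\tau$, so it contributes $O(\epsilon\log\epsilon)$. The curvature term does not depend on the flag. Hence the principal value of $\int(\sm_F-\sm_{F'})(\tau,\cdot)$ is the same for both metrics, and \eqref{eq:split} gives the first claim.

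The same argument applies to any two of the four flags $F_\pm^>,F_\pm^<$ and to smooth metrics on $V_+$ and $V_-$. So we may compute all their principal values with one smooth metric on $V_+$. Then $\bc_+-\bc_-$ is the principal value for $(F_+^>,F_-^>)$ minus that for $(F_+^<,F_-^<)$. By \eqref{eq:split}, this is $-\int\Gamma$.
\end{proof}

Let $\varphi$ be a solution on $X$ of $\Delta\varphi=\Gamma(z_2)\,\delta_0(t_2)$, where $\delta_0$ is the Dirac measure. It is continuous, because $\Gamma$ lies in every $L^p$ with $p<\infty$. By the lemma, we can normalize it so that its mean over $z_2$ is $-\bc_\pm t_2$ for $\pm t_2\ge0$.

\subsection{The minimum principle}

For a smooth family of paths $h(b)$, put $\phi_a=h^{-1}\partial_{t_a}h$. We consider the monopole equation \emph{in the variable $b$},
\begin{equation}\label{eq:mono}
\partial_{t_2}\phi_2+K_{2\bar2}=0 .
\end{equation}
On a ball $\Omega\subset X$, this is the Hermitian Yang--Mills equation for $S^1$-invariant metrics on the flat K\"ahler manifold $\Omega\times S^1$. By Donaldson's theorem \cite{do:bvp}, that equation has a unique smooth solution with given smooth boundary values. Uniqueness makes the solution invariant. The implicit function theorem makes it smooth in the parameters $(t_1,z_1)$.

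\begin{Lemma}\label{le:squares}
If \eqref{eq:mono} holds, then
\[
\Delta T_F=\|\partial_{t_2}\phi_1+K_{2\bar1}\|^2+\|\db_2\phi_1-\db_1\phi_2\|^2-\partial_{t_1}J+\chi,
\]
where $J=2\re\int\tr(\phi_2K_{2\bar1})$, and all integrals are over $z_1$.
\end{Lemma}

\begin{proof}
We have $(\partial_{t_2}\phi_1)^*=\partial_{t_1}\phi_2$ and $(\db_a\phi_b)^*=\partial_{t_b}(h^{-1}\partial_ah)$. Direct differentiation and \eqref{eq:var} give the first two of the identities
\begin{align*}
\Delta\tfrac12\|\phi_1\|^2&=\|\partial_{t_2}\phi_1\|^2+\|\db_2\phi_1\|^2+\int\tr\bigl(\phi_1\,\partial_{t_1}(\partial_{t_2}\phi_2+K_{2\bar2})\bigr),\\
\partial_{t_2}^2\sM_F&=\|\db_1\phi_2\|^2-\int\tr(K_{1\bar1}\,\partial_{t_2}\phi_2),\\
\partial_2\db_2\sM_F&=\|K_{2\bar1}\|^2-\int\tr(K_{1\bar1}K_{2\bar2})+\chi .
\end{align*}
The third is the formula of Bott and Chern \cite{bc}. To check it, note that both sides have the same variation, by $\dot K_{a\bar b}=\db_b\nabla_as$ and the Bianchi identity. Both tend to zero for a fixed splitting and $f_i=Ni$, $N\to\infty$.

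Adding the three identities and using \eqref{eq:mono} leaves $\chi$ and four squares. The cross terms in the two squares of the statement are
\[
2\re\int\tr\bigl(\partial_{t_1}\phi_2\,K_{2\bar1}-\partial_{t_1}(h^{-1}\partial_2h)\,\db_1\phi_2\bigr).
\]
After an integration by parts in $z_1$, this is $\partial_{t_1}J$.
\end{proof}

\begin{Proposition}\label{pr:sub}
The function $\cI-\varphi$ is subharmonic on $X\setminus(\{0\}\times S)$.
\end{Proposition}

\begin{proof}
Let $\Omega$ be a small closed ball. There are two cases.

\textbf{Case 1:} $\Omega$ does not meet $t_2=0$. Say $t_2>0$. Over $\Omega$, choose splittings for both flags with $\beta_2=0$; these are obtained by gluing local holomorphic splittings with a partition of unity in $z_1$. Take as \emph{model ends} these splittings with $f_i=Q_i+2i\log|t_1|$. They satisfy \eqref{eq:mono}, and their energy beyond $|t_1|=R$ tends to zero uniformly on $\Omega$. By \eqref{eq:curv}, on the model ends
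\[
J=-2\sum\lambda^i_{12}\,\partial_{t_2}Q_i,\qquad
\Delta B_F=\tfrac23\sum\partial_{t_2}^2(Q_i\,\partial_{t_1}Q_i),
\]
and therefore $J+\Delta B_F=\frac23\chi t_1$.

Let $h(b)$ be a family with model ends which solves \eqref{eq:mono}. By Lemma~\ref{le:squares}, for large $R$ the Laplacian of \eqref{eq:half} is at least
\[
J(0)-J(R)+\tfrac23\chi R-\Delta B_F(R)=J(0).
\]
The negative half-line gives at least $-J(0)$. So $\cE_+(b,h(b))$ is subharmonic.

By Lemma~\ref{le:tail}, $\cI$ is the infimum of the continuous functions $\cE_+(b,h(b))$, over all smooth families with model ends. So it is upper semicontinuous, and its mean over $\partial\Omega$ is approximated by the means of minima of finitely many such functions. Glue the corresponding families by a partition of unity on $\partial\Omega$ whose overlaps have small measure. Their convex combinations have bounded energy, so the mean energy of the glued family approximates the mean of $\cI$.

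Extend this family to $\Omega$ by solving \eqref{eq:mono} for each $(t_1,z_1)$. By uniqueness the extension has model ends. Its energy at the centre is at most its mean energy on $\partial\Omega$. This proves the sub-mean value inequality for $\cI$.

\textbf{Case 2:} $\Omega$ meets $t_2=0$ but not $\bbR\times S$. We use the same model ends, built from $F_+$ and from splittings common to $F_+$ and $F_-$. The entry $\beta_{ij}$ vanishes unless $i$ precedes $j$ in both orders. So these ends have uniformly small energy on all of $\Omega$, and Case 1 shows that the infimum of $\cE_+$ over paths with these ends is subharmonic on $\Omega$.

Let $\vartheta_i=-\partial_2\db_2\kappa_i$, which is the constant $\lambda'^{\,i}_{22}-\lambda^i_{22}$. Then
\[
T_F-T_{F'}=\sum d_i\kappa_i,\qquad D_F-D_{F'}=-\tfrac16t_2^2\sum d_i\vartheta_i,
\]
and on the ends $B_F-B_{F'}=\sum\dot p_i\,(\kappa_i+\frac16\vartheta_it_2^2)$. By \eqref{eq:half},
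\[
\cE_+-\cE_-=t_2\Gamma-\tfrac16t_2^3\,\partial_2\db_2\Gamma .
\]
This function is harmonic, vanishes at $t_2=0$, and has normal derivative $\Gamma$ there. We obtain $\cI$ by subtracting it on the side $t_2<0$. Hence $\Delta\cI\ge\Gamma\delta_0=\Delta\varphi$.
\end{proof}

\subsection{The behaviour at infinity}

\begin{Proposition}\label{pr:harm}
The function $\cI-\varphi$ extends to a harmonic function on $X$.
\end{Proposition}

\begin{proof}
It is bounded above near $\{0\}\times S$ and is not identically $-\infty$, so it extends to a subharmonic function. Its mean over $z_2$ is a convex function of $t_2$. We show that this mean is at most $o(|t_2|)$. It is then constant, and so the positive measure $\Delta(\cI-\varphi)$ vanishes. We treat $t_2=R\to+\infty$, and denote means over $z_2$ by a bar.

Normalize the walls in the open upper half-plane by $\tau_2=1$. Let $h(t_1)$ be a path of metrics on $V_+$ over $E^2$. For a wall with flag $F$ on its right and $F'$ on its left,
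\[
\bar e_F-\bar e_{F'}=-\partial_{t_1}Y_\tau,\qquad Y_\tau(t)=\bar B_F-\bar B_{F'}-\bc_{F,F'}(e_1,t).
\]
Integrate these identities from $t_1=0$ to the respective walls and add. We find
\begin{equation}\label{eq:sectors}
\bar\cE_++\bc_+R=\int_{-\infty}^\infty\bar e_{F(t_1,R)}\,dt_1-\sum_\tau Y_\tau(R\tau),
\end{equation}
where $F(t)$ is the flag of the sector containing $t$. By \eqref{eq:match} and Lemma~\ref{le:cross},
\[
Y_\tau(R\tau)=R\sum_i\lambda^i(e_1,\tau)\int_{E^2}(f_i-f_i'-\kappa_i).
\]

Fix $\epsilon>0$. The last integrand vanishes for the moderate metric $g^*$ of Lemma~\ref{le:cross}. Patch $g^*$ linearly with a fixed smooth metric in a small neighbourhood of $Z$. There the integrand is $O(|\log|\zeta||)$. So we get a smooth metric $g_\tau$, independent of $R$, with $|Y_\tau|\le\epsilon R$.

Let the path cross the wall at the metric obtained from $g_\tau$ by adding $Q_i(R\tau)$ to each $f_i$. This only rescales the orthogonal summands of the filtration which both flags refine. So it has the same description in terms of $F'$, and it leaves $Y_\tau$ unchanged.

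Inside a sector, describe the path by its splitting and by $u_i=f_i-Q_i$. At the walls these data are independent of $R$. Starting from each wall, move them in unit time to a fixed splitting and to $u_i=Ni$. Keep them constant in between. Since $Q_i\le Q_j$ on the sector for $i<j$, the cost is at most $C_{\epsilon,N}+Ce^{-N}R$, with $C$ independent of $\epsilon$ and $N$. On the two unbounded intervals, add to $u_i$ the term $2i\log$ of the distance from the wall, at a cost independent of $R$. As $\epsilon$ and $N$ are arbitrary, the infimum of \eqref{eq:sectors} is at most $o(R)$.
\end{proof}

\section{Semisimplicity and tensor products}

\subsection{Bounded minimizing paths}

Put $b_0=(0,z_0)$, $\zeta=z_2-z_0$, and $\varrho=(t_2^2+4|\zeta|^2)^{1/2}$, which is the distance from $b_0$. By the theory of elementary divisors, there is a closed disc $D\subset E$ and a frame $v_a$ of $V_+$ near $D\times\{z_0\}$ such that the $\zeta^{-n_a}v_a$ form a frame of $V_-$. On $D$, the bundle $G^k$ is spanned by the $v_a$ with $n_a\ge k$.

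Let $g_b$ be the diagonal metric with $|v_a|^2=(\varrho+t_2)^{n_a}$. This is a sum of Dirac monopoles. Away from $b_0$ it solves \eqref{eq:mono}, and it is smooth on $V_\pm$ for $\pm t_2\ge0$. For a path $h$, put
\[
\mathfrak d(b,h)=\int_D\log\bigl(\tr(g_b^{-1}h(0))+\tr(h(0)^{-1}g_b)\bigr)\ge0 .
\]

\begin{Proposition}\label{pr:bounded}
There is a constant $C$ such that, for all $b\ne b_0$ near $b_0$, the infimum $\cI(b)$ is approached by admissible paths with $\mathfrak d(b,h)\le C$.
\end{Proposition}

\begin{proof}
Choose a small ball $\Omega$ about $b_0$ whose equator avoids the countable set of Lemma~\ref{le:stable}. At each point of $\partial\Omega$, all nonzero proper subobjects have $\delta>0$.

Consider paths at points of $\partial\Omega$ with $\cE\le\cI+1$. Write $h(0)=g_0e^s$, with $g_0$ a fixed metric on $V_\pm$. Rescale so that $\int\tr s=0$, which does not change the energy. Then $\|s\|$ is bounded. Otherwise Proposition~\ref{pr:degen} would give a nonzero traceless limit, and hence a nonzero proper subobject with $\delta\le0$. So the assertion holds on $\partial\Omega$, with some constant $C'$.

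For $\epsilon>0$, let $\cI_\epsilon(b)=\inf_h(\cE+\epsilon\mathfrak d)$. If two metrics $g,g'$ solve \eqref{eq:mono}, then $\log\tr(g^{-1}g')$ is subharmonic \cite[Lemma 3.1]{si}. Hence $\mathfrak d$ is subharmonic along solutions, and the proof of Proposition~\ref{pr:sub} applies without change to $\cI_\epsilon-\varphi$. By Proposition~\ref{pr:harm}, the difference $\cI_\epsilon-\cI$ is subharmonic on a neighbourhood of $\Omega$ with $b_0$ removed.

A fixed test path bounds this difference above by $O(|\log\varrho|)=o(1/\varrho)$. So the maximum principle gives $\cI_\epsilon-\cI\le\epsilon C'$ on $\Omega\setminus\{b_0\}$. Thus there is a path with
\[
(\cE-\cI)+\epsilon\mathfrak d\le\epsilon(C'+1).
\]
Both terms on the left are nonnegative, and $\epsilon$ is arbitrary.
\end{proof}

\subsection{Construction of a complement}

\begin{proof}[Proof of Theorem~\ref{th:core}]
Let $W$ be a nonzero proper subobject of $U=G^k/G^{k+1}$, with inverse image $\widetilde W\subset G^k$. Take $b_j=(\epsilon_j,z_0)$ with $\epsilon_j\downarrow0$. The bundle and the flags are now fixed, and the weights $w_i$ are $O(\epsilon_j)$. By Proposition~\ref{pr:bounded} and Lemma~\ref{le:tail}, there are paths $h_j$, adapted to $\widetilde W$ and to all the $G^l$, with
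\[
\cE(h_j)\le\cI(b_j)+\epsilon_j\le C,\qquad\mathfrak d(b_j,h_j)\le C .
\]
Rescaling by $e^{-1}$ on $\widetilde W$ cannot lower the energy by more than $\epsilon_j$. By Lemma~\ref{le:add}, $\Theta_{\widetilde W}(h_j)=O(\epsilon_j)$. The corresponding term for $W\subset U$ is a part of this one, so
\begin{equation}\label{eq:theta}
\Theta_W(h_j)=O(\epsilon_j).
\end{equation}

Give $U_l=G^l/G^{l+1}$ the induced path multiplied by $(2\epsilon_j)^{-l}$. This factor changes its energy by $o(1)$, so by Lemma~\ref{le:add} the sum of these energies is bounded above. Write the value at $t_1=0$ as $g_0e^{s_{l,j}}$. The bound on $\mathfrak d$ shows that $s_{l,j}$ is bounded in $L^1(D)$.

We claim that $m_j=\max_l\|s_{l,j}\|$ is bounded. Each of the energies is at least $-C\epsilon_j(1+m_j)$, hence each is at most $C+C\epsilon_jm_j$. If $m_j\to\infty$, apply Proposition~\ref{pr:degen} to a piece where the maximum is attained. The limit has norm one and constant eigenvalues, but it vanishes on $D$. This is impossible.

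Now multiply the path on $U$ by $1/\epsilon_j$ on $W$. By \eqref{eq:theta} and Lemma~\ref{le:add}, its energy stays bounded above. Its distance from $g_0$ at $t_1=0$ is $(\operatorname{rk}W)^{1/2}|\log\epsilon_j|+O(1)$. Proposition~\ref{pr:degen} gives a limit $s$, and we may assume convergence almost everywhere.

By Fatou's lemma, at almost every point of $E$ the metrics $g_0e^{s_{k,j}}$ have a subsequence converging to a metric. At such a point $s\ge0$, and its kernel is the orthogonal complement of $W$ for that limiting metric. So $W'=\ker s$ is a subobject which is generically complementary to $W$. By Lemma~\ref{le:alg}, $W$ and $W'$ correspond to submodules of $\psi^k\bV$. These are complementary, because no subquotient of $\psi^k\bV$ has torsion.
\end{proof}

This completes the proof of Theorem~\ref{th:main}.

\subsection{Restrictions, direct images, and products}

Let $u_1,\dots,u_m$ be commuting monomials whose exponents are part of a basis of $\bbZ^{2n}$. Call $M$ \textbf{proper} along them if it is finitely generated over their centralizer.

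\begin{Corollary}\label{co:proper}
If $M$ is semisimple, holonomic, and proper along $u_1,\dots,u_m$, then $M/\sum_i(u_i-c_i)M$ is semisimple for all $c_i\in\bbC^*$.
\end{Corollary}

\begin{proof}
We may assume that the $u_i$ are the last $m$ of the $x_i$. Since $M$ is finitely generated over $\cA_{n-1}[x_n^{\pm1}]$, it has no $\bbC[x_n]$-torsion, and we can take $M_0=M$. Then $\Lambda_+=\Lambda_-$ and $M/\pi M=\psi^0M$. This module is proper along the remaining $u_i$, and we conclude by induction.
\end{proof}

For $u_i=x_i$ this concerns restriction to a subtorus. For $u_i=y_i$ and $c_i=1$ it concerns the direct image, that is, summation over the variables $x_i$.

Exterior products of semisimple holonomic modules are semisimple and holonomic. The hopfish product $M\otimes_{\boldsymbol\Delta}M'$ of two $\cA_n$-modules is obtained from $M\otimes M'$ by setting the monomials $x_i\otimes x_i^{-1}$ equal to $1$. The composite $P\otimes_{\cA_m}P'$ of two bimodules is obtained in the same way from the $2m$ commuting operators $p\otimes p'\mapsto pz^{-1}\otimes zp'$, where $z$ is a generator of $\cA_m$.

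\begin{Corollary}
Hopfish products of semisimple holonomic modules, and composites of semisimple holonomic bimodules, are semisimple whenever the exterior product is proper along these monomials. For any two simple modules over the irrational rotation algebra, the hopfish product is either simple or zero, or the filtration of Proposition~\ref{pr:restrict} applies to it and has semisimple layers.
\end{Corollary}

\begin{Corollary}
Let $Y(q^{e_i}x)=A_i(x)Y(x)$, $1\le i\le n$, be a compatible system over $\bbC(x_1,\dots,x_n)$ which is completely reducible; equivalently, its Galois group is reductive. Suppose that no $A_i^{\pm1}$ has a pole along any of the hypersurfaces $x_n\in cq^{\bbZ}$. Then the system obtained by setting $x_n=c$ is completely reducible.
\end{Corollary}

\begin{proof}
Every rational system is the localization of a holonomic submodule, and holonomic modules have finite length \cite{sa:q}. So our system is the localization of a semisimple holonomic module $M$. At the generic point of $x_n=c$, both $\Lambda_\pm$ are the standard lattice. The restricted system is therefore the localization of $\psi^0M$.
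\end{proof}

Two remarks relate these results to the example with which we began.

\begin{Remark}
In the notation of \cite{btw}, $x$ and $y$ are the right actions of $a_{01}$ and $a_{10}$, and $q=e^{-i\lambda}$ for the rotation angle $\lambda$. A module $T^\alpha_{p_1q_1}$ with $p_1\ne0$ is finitely generated over $\bbC[x^{\pm1}]$, so its exterior product with any holonomic module is proper. This accounts for the semisimplicity of the products computed there, the remaining case being the first alternative of Proposition~\ref{pr:restrict}.
\end{Remark}

\begin{Remark}
The filtration cannot be dispensed with. Let $f(qx)=(1-x)f(x)$. The modules generated by $f$ and by $1/f$ are simple. Their hopfish product is the module of rational functions on $\bbC^*$ with at most simple poles, all in $q^{\bbZ}$. It is a nonsplit extension of a torsion module by $\bbC[x^{\pm1}]$.
\end{Remark}

\end{document}
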